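\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\bF}{\overline{\mathbb{F}}_p}
\newcommand{\Zb}{\breve{\mathbb{Z}}_p}
\newcommand{\Qb}{\breve{\mathbb{Q}}_p}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
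\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sK}{\mathsf{K}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}

\title[Siegel series and height strata]{Special values of the Siegel series and intersection numbers on height strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cho and Yamauchi matched an inductive formula of the Siegel series with the recursion of Gross and Keating, and predicted a geometric counterpart in higher dimension. We give this counterpart on $\mathrm{GSpin}$ Rapoport--Zink spaces of hyperspecial level, in every dimension and for every odd prime. It involves special cycles of all codimensions. For each $h\geq 2$ we prove that the intersection number of a special cycle with the $h$-th height stratum, regularized by an Euler--Poincar\'e measure, is an explicit multiple of the value of the Siegel series at distance $h/2$ from the center. The case $h=0$ is the local arithmetic Siegel--Weil formula of Li and Zhang, which starts our induction. We also prove the conjecture on dyadic lattices on which the analytic formula of Cho and Yamauchi was conditional.
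\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{On the comparison of Cho and Yamauchi}
Gross and Keating \cite{GK} computed the local intersection multiplicity of three modular correspondences from the recursion
\begin{equation}\label{eqGK}
\alpha_p(a_1,a_2,a_3)=\alpha_p(a_1,a_2,a_3-2)+\mathcal T_{a_1,a_2},
\end{equation}
whose last term is an intersection multiplicity of two correspondences in characteristic $p$. Cho and Yamauchi \cite[Theorem 1.3]{CY} showed that \eqref{eqGK} is, term by term, the derivative of an inductive formula of the Siegel series. Their analytic formula exists in every rank, and in \cite[\S1.6.1]{CY} they predicted a parallel geometric formula in every dimension.

Since then, Li and Zhang \cite{LZ} have proved the local arithmetic Siegel--Weil formula for $\mathrm{GSpin}$ at odd primes. They also computed the degree of the horizontal part of a special $1$-cycle \cite[Corollary 5.8.1]{LZ}. These results generalize the formulas for $\alpha_p$ and $\mathcal T$. Later work treats other base fields and levels \cite{Li,HZZ} and singular Fourier coefficients \cite{Chen,CZ}. The inductive formula, however, lowers the rank by an arbitrary amount and moves the variable away from the center. To read it geometrically one needs a local identity for special cycles of every codimension. Our main result, Theorem \ref{main}, is this identity.

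\subsection{On the Siegel series}
Let $\fo$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\pi$ and residue field of order $f$. Let $L$ be an integral quadratic $\fo$-lattice of rank $r$, with Siegel series $\cF_L(X)$, Gross--Keating invariant $(a_1,\dots,a_r)$ and optimal basis $(e_1,\dots,e_r)$. Put $a_0=0$. We call $d\in\{1,\dots,r\}$ a \emph{cut} if $a_{r-d}<a_{r-d+1}$. Write $L=L_0\oplus N$, where $L_0$ is spanned by the first $r-d$ basis vectors and $N$ by the others. Let $\cG_j$ be the set of lattices $L'$ between $L$ and $L+\pi^{-1}N$ with $L'/L$ of length $j$. Put
\[
c_j=(-1)^{j-1}f^{j(j-1)/2},\qquad P_d(X)=\prod_{i=0}^{d-1}(1-f^iX)(1+f^{i+1}X).
\]

\begin{Thm}\label{analytic}
For every $p$ and every cut $d$,
\[
\cF_L(X)=\sum_{j=1}^dc_j\,(f^{r+1}X^2)^j\sum_{L'\in\cG_j}\cF_{L'}(X)+P_d(X)\,\cF_{L_0}(f^dX).
\]
Moreover, Conjecture 4.4 of \cite{CY} is true.
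\end{Thm}

In \cite[Theorem 1.2]{CY} the formula is obtained for the smallest cut, assuming that conjecture and the integrality of $L+\pi^{-1}N$. The conjecture is verified there for odd $p$ and for anisotropic $\Z_2$-lattices.

\subsection{The comparison in all codimensions}
Let $p$ be odd and $k\geq2$. Let $\cN$ be the $\mathrm{GSpin}$ Rapoport--Zink space of the split self-dual lattice $H_k$ of rank $2k$, taken modulo $p^{\Z}$. It has dimension $2k-1$ and two connected components. Each nonzero $x$ in the space $\V$ of special quasi-endomorphisms defines a divisor $\cZ(x)$. There is a chain
\[
\cN=\cN_0\supset\cN_1\supset\cN_2\supset\cdots
\]
in which $\cN_1$ is the special fiber and $\cN_h$ is the locus of height at least $h$. It is cut out by $p$ and the Hasse invariants $v_1,\dots,v_{h-1}$.

Let $0\leq h\leq 2k-1$, and let $L\subset\V$ be a nondegenerate lattice of rank $r=2k-1-h$ with basis $x_1,\dots,x_r$. The intersection of $\cN_h$ with the $\cZ(x_i)$ usually has infinitely many irreducible components, but it is proper modulo a torsion-free cocompact lattice $\Gamma\subset\SO(L^\perp)$. We put
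\[
I_h(L)=\frac{1}{2\chi(\Gamma)}\deg\Big(\Gamma\backslash\big(\cZ(x_1)\cdots\cZ(x_r)\cdot\cN_h\big)\Big),
\]
where the intersection is derived and $\chi(\Gamma)$ is the Euler characteristic. If $L^\perp$ is anisotropic, then $\Gamma=1$. If $L^\perp$ is a hyperbolic plane, which forces $h=1$, then $\chi(\Gamma)=0$, and $I_1(L)$ is instead minus the degree of the tautological bundle on one period of the special $1$-cycle. The precise formulation is Definition \ref{defI}.

Let $\cF_L^\circ$ be the normalized Siegel series and $\xi_L\in\{0,\pm1\}$ the usual sign (Section \ref{secnot}). Put
\begin{equation}\label{eqD}
\cD_h(L;Y)=\frac{\prod_{0\leq j<h/2}(1-p^{2j}Y^2)}{1-\xi_L\,p^{(h-1)/2}\,Y}\;\cF^\circ_L(p^{h-k}Y).
\end{equation}

\begin{Thm}\label{main}
For all $k$, $h$ and $L$ as above,
\[
I_h(L)=-\frac{d}{dY}\Big|_{Y=1}\cD_h(L;Y).
\]
In particular, if $h\geq2$, or if $h=1$ and $\xi_L\neq1$, then
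\begin{equation}\label{eqvalue}
I_h(L)=\frac{2\prod_{1\leq j<h/2}(1-p^{2j})}{1-\xi_L\,p^{(h-1)/2}}\;\cF_L^\circ(p^{h-k}).
\end{equation}
\end{Thm}

The case $h=0$, and the case $h=1$ with $\xi_L\neq1$, are the two results of Li and Zhang quoted above. The center of the functional equation of $\cF_L^\circ$ is $p^{h/2-k}$. Thus each further Hasse invariant moves the point of evaluation half a step away from the center.

With Theorem \ref{main}, every term of the inductive formula becomes an intersection number.

\begin{Thm}\label{geometric}
If $L$ is integral and $d$ is a cut, then
\[
I_h(L)=\sum_{j=1}^d(-1)^{j-1}p^{\,hj+j(j-1)/2}\sum_{L'\in\cG_j}I_h(L')+I_{h+d}(L_0).
\]
\end{Thm}

For $d=1$ this reads $I_h(L)=p^hI_h(L')+I_{h+1}(L_0)$. When $k=2$, the cases $h=0,1,2$ of this relation are \eqref{eqGK} and the recursions in ranks $2$ and $1$ of \cite[\S6]{CY}.

\subsection{Applications}
Theorem \ref{main} carries over to all self-dual lattices of rank at least $3$ (Corollary \ref{allV}). For any lattice $L$ of rank $r$, it realizes each value $\cF_L^\circ(p^s)$ with integral $s\geq(1-r)/2$ by an intersection number on a special fiber, so these numbers determine the whole Siegel series (Corollary \ref{allvalues}). It also holds, up to a positive constant, for the strata of the supersingular locus defined by the Artin invariant (Theorem \ref{artin}).

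\subsection{Method and limitations}
The main step compares
\[
I_h(M+\Z_ppx)-p^hI_h(M+\Z_px)\quad\text{with}\quad I_{h+1}(M)
\]
for small $x\in M^\perp$, without using the Siegel series. If $M^\perp$ is anisotropic, this is a computation on formal arcs. It reflects the leading term $v_ht^{p^h}$ of the $p$-series of a formal group of height $h$. If $M^\perp$ is isotropic, it is a germ expansion of orbital integrals, and this is where $\chi(\Gamma)$ enters. The idea of reaching a lower rank by letting one vector tend to zero was used by Chen \cite{Chen} in corank one.

We do not reprove the theorem of Li and Zhang. It is the base of our induction, and Theorem \ref{geometric} depends on it. The geometric statements are not proved here for $p=2$.

\subsection{Organization}
Section \ref{secnot} fixes notation and Section \ref{secan} proves Theorem \ref{analytic}. The intersection numbers are defined in Section \ref{secdef}, and the main step is carried out in Section \ref{secind}. Section \ref{seccomp} proves Theorems \ref{main} and \ref{geometric}. The applications are in Sections \ref{secapp1} and \ref{secapp2}.

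\section{Notations}\label{secnot}
\begin{itemize}
\item A quadratic form $q$ has the bilinear form $(x,y)=q(x+y)-q(x)-q(y)$. Lattices are nondegenerate unless we say otherwise. We call $L$ integral if $q(L)\subset\fo$, and we write $L^\vee$ for its dual.
\item $H_k$ is the sum of $k$ hyperbolic planes over $\fo$. Push the Haar probability measure of $\Hom(L,H_k)$ forward to the module of integral forms on $L$ by $\theta\mapsto q\circ\theta$. The local density $\alpha(L,H_k)$ is the density of this measure at the form of $L$. For large $k$ the Fourier series of the density converges absolutely, so the density is continuous at degenerate forms as well.
\item $\cF_L$ is the polynomial with $\cF_L(f^{-k})=\alpha(L,H_k)$ for large $k$. It is $0$ if $L$ is not integral and $1$ if $L=0$.
\item If the rank $r$ of $L$ is even, $\xi_L$ is $1$, $-1$ or $0$ according as the discriminant algebra of $L$ is split, an unramified field or a ramified field. If $r$ is odd, $\xi_L=0$. As in \cite[\S2]{IK2}, the polynomial $\cF_L^\circ$ is defined by
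\[
\cF_L(X)=\frac{(1-X)\prod_{1\leq i\leq r/2}(1-f^{2i}X^2)}{1-\xi_Lf^{r/2}X}\;\cF^\circ_L(X).
\]
\item For the Gross--Keating invariant, optimal and reduced bases, and the extended Gross--Keating datum, see \cite{IK1} and \cite[\S3]{IK2}. For odd $p$, an orthogonal basis ordered by valuation is optimal.
\item From Section \ref{secdef} on, $\fo=\Z_p$ with $p$ odd. We write $\Zb$ for the Witt ring of $\bF$ and $\Qb$ for its fraction field. Euler characteristics of sheaves are computed with $\Zb$-lengths. The symbol $\SO(W)$ denotes the group of $\Q_p$-points.
\item A statement about a given vector $x$ holds \emph{for small $x$} if it holds for $p^ix$ for all large $i$.
\end{itemize}

\section{Inductive formulas of the Siegel series}\label{secan}

We begin with a formula for an arbitrary direct summand. The device of splitting off hyperbolic planes is the one used for the induction formulas of \cite{Kat} and \cite[\S5]{IK2}.

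\begin{Prop}\label{universal}
Let $L=M\oplus N$ be integral of rank $r$, where $N$ has rank $d$ and $q(N)\subset\pi\fo$. The summands may be degenerate. For $t\in\Hom(M,N)$ put $M_t=\{m-t(m):m\in M\}$. If $k$ is large and $X=f^{-k}$, then
\[
\cF_L(X)-\sum_{j=1}^dc_j(f^{r+1}X^2)^j\sum_{L'\in\cG_j}\cF_{L'}(X)=P_d(X)\int_{\Hom(M,N)}\alpha(M_t,H_{k-d})\,dt .
\]
\end{Prop}

\begin{proof}
We compute in two ways the contribution to $\alpha(L,H_k)$ of the maps $\theta$ for which $\psi=\theta|_N$ is injective modulo $\pi$.

A lattice $L'\in\cG_j$ corresponds to a $j$-dimensional subspace of $N/\pi N$, and $\theta$ extends to $L'$ exactly when $\psi\bmod\pi$ kills this subspace. The maps which extend contribute $f^{(r+1-2k)j}\alpha(L',H_k)$, by the change of variables in \cite[Proposition 3.7]{CY}. The M\"obius function of the poset of subspaces is $(-1)^jf^{j(j-1)/2}$. So M\"obius inversion gives the left side.

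Now fix $\psi$. By Witt's theorem over local rings \cite[\S4]{Kne}, we have $H_k=(\psi N\oplus N^*)\perp H_{k-d}$, where $q(N^*)=0$ and $N^*$ is dual to $\psi N$. Accordingly write $\theta|_M=\psi t+s+y$. With respect to $L=M_t\oplus N$, the form $q\circ\theta$ has three blocks: $q\circ y$ on $M_t$, the pairing given by $s$, and $q\circ\psi$ on $N$. For fixed $t$ these blocks are independently distributed. Their densities at the form of $L$ are $\alpha(M_t,H_{k-d})$, $1$, and the primitive density of $N$. The last is $P_d(X)$, by the smoothness in \cite[Theorem 3.9]{CY} and the count \cite[(3.8)]{CY}. Integration over $t$ gives the right side. Both densities are continuous in the form of $L$, so they agree at that form.
\end{proof}

\begin{proof}[Proof of the formula in Theorem \ref{analytic}]
Apply Proposition \ref{universal} with $M=L_0$. Replace $e_i$ by $e_i-t(e_i)$ for $i\leq r-d$. The new basis of $L$ is optimal by \cite[Theorem 0.2]{IK1}. Since $d$ is a cut, its first $r-d$ vectors form an optimal basis of $M_t$, with invariant $(a_1,\dots,a_{r-d})$ \cite[Theorem 0.3]{IK1}. So the extended Gross--Keating datum of $M_t$ is a truncation of that of $L$, and is independent of $t$ \cite[Theorem 0.4]{IK1}. This datum determines the Siegel series \cite[Theorem 1.1]{IK2}. Hence the integrand is constantly $\cF_{L_0}(f^dX)$, as observed for the smallest cut in \cite[Remark 4.3]{CY}.
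\end{proof}

The next proposition, together with \cite[Lemma 4.5]{CY} for odd $p$, proves \cite[Conjecture 4.4]{CY}.

\begin{Prop}
Let $p=2$, let $(e_i)$ be a reduced basis of $L$, and let $d$ be a cut. If $M'\supset L_0$ is an integral lattice of rank $r-d$, then $(M',N)\subset\pi\fo$. Hence $M'\oplus N$ is integral, and $N$ lies in the radical of its reduction modulo $\pi$.
\end{Prop}

\begin{proof}
Put $l=r-d$. Let $\sigma$ be the involution of the reduced basis, with the sets $\cP^0,\cP^\pm$ of \cite[Definitions 3.3 and 3.5]{IK2}. For $i\neq j$ we have $\ord(e_i,e_j)\geq(a_i+a_j)/2$, with equality exactly when $j=\sigma(i)$. Also $\ord(e_j,e_j)>a_j$, since $p=2$.

Call $i\leq l$ \emph{unpaired} if $\sigma(i)=i$ or $\sigma(i)>l$. Such an $i$ lies in $\cP^0\cup\cP^-$, so $\ord q(e_i)=a_i$. We claim that distinct unpaired indices $i,i'$ have $a_i\not\equiv a_{i'}\bmod2$. Suppose not. They cannot both lie in $\cP^0$, by the definition of admissibility. If $i\in\cP^0$ and $i'\in\cP^-$, then $\sigma(i')>i$, although $i$ is the last index in $\cP^0\cup\cP^+$ with its parity of $a_i$. If $i<i'$ both lie in $\cP^-$, then $i'<\sigma(i)$, although $i$ is the last index of $\cP^-$ before $\sigma(i)$ with that parity. This proves the claim.

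Let $0\neq x=\sum_{i\leq l}x_ie_i\in M'$. Put $s=-\min_i(2\ord x_i+a_i)$, and suppose that $s>a_l$. Let $i$ attain the minimum. If $j=\sigma(i)\leq l$ and $j\neq i$, then $x_i(e_i,e_j)$ is the only term of least order in $(x,e_j)$. So $\ord(x,e_j)=(a_j-s)/2<0$, which is impossible. Thus $i$ is unpaired, and $a_i\equiv s\bmod 2$. By the claim, $i$ is unique. Then $\ord q(x)=-s<0$, which is also impossible. Therefore $s\leq a_l$, and $\ord(x,e_j)\geq(a_j-s)/2>0$ for $j>l$. The last assertion follows because $q(N)\subset\pi\fo$.
\end{proof}

\section{Local intersection numbers on the height strata}\label{secdef}

\subsection{The Rapoport--Zink space}
Let $\cN$ be the quotient by $p^\Z$ of the basic Rapoport--Zink space of $\mathrm{GSpin}(H_k)$ constructed in \cite{HP}, and let $\cX$ be its universal $p$-divisible group. The space $\V$ is the sum of $k-2$ hyperbolic planes and the anisotropic quaternary space $\mathbb B$. The group $\SO(\V)$ acts on $\cN$. For $L\subset\V$, the special cycle $\cZ(L)$ is the locus where all elements of $L$ are endomorphisms of $\cX$. A \emph{vertex lattice} is a lattice of full rank with $p\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$; these are the duals of those in \cite{HP}. Its type is $\dim\Lambda^\vee/\Lambda$. We use the following known facts.

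\begin{enumerate}
\item[(N1)] \cite[Theorems A and D]{HP} $\cN$ is formally smooth over $\Zb$ of relative dimension $2k-2$. It uniformizes the completion of a $\mathrm{GSpin}$ Shimura variety along the supersingular locus. Its two components are exchanged by the elements whose spinor norm has odd valuation.
\item[(N2)] \cite[Theorems C and D, \S6]{HP} The types of vertex lattices in $\V$ are $2\nu$ with $1\leq\nu\leq k-1$. The scheme $S_\Lambda=\cZ(\Lambda)_{\rm red}$ is smooth and projective of dimension $\nu-1$, with one component in each component of $\cN$. For $\nu=k-1$ these give the irreducible components of $\cN_{\rm red}$. For a closed point $z$, the set $\Lambda(z)=\{x:z\in\cZ(x)\}$ is a vertex lattice.
\item[(N3)] \cite[\S4]{MP} The endomorphisms of the Dieudonn\'e crystal of $\cX$ have a direct summand $\cL$. It is a self-dual quadratic crystal with Frobenius $\Phi$, and $\det\cL$ has a $\Phi$-fixed generator of self-pairing $(-1)^k$. It is isoclinic exactly where $\cX$ is supersingular. Its vector bundle $\cV$ has an isotropic line $\omega=F^1$ with orthogonal $F^0$. The connection identifies the tangent bundle of $\cN/\Zb$ with $\Hom(F^1,F^0/F^1)$. Over a formally smooth $\Zb$-algebra $S$ with a Frobenius lift $\sigma$, there are local coordinates $(\alpha,y,\beta)\in S\oplus S^{2k-2}\oplus S$ with $F^0=\{\alpha=0\}$, $F^1=\{\alpha=y=0\}$ and
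\begin{equation}\label{eqPhi}
\Phi(\alpha,y,\beta)=g\cdot(p^{-1}\sigma\alpha,\ \sigma y,\ p\,\sigma\beta),
\end{equation}
where $g=(g_{ij})_{1\leq i,j\leq3}$ is an invertible block matrix.
\item[(N4)] \cite[Proposition 4.10.1]{LZ}, \cite[\S5]{MP} For $x\neq0$, $\cZ(x)$ is a Cartier divisor, possibly empty. Over it, $x$ has a $\Phi$-fixed crystalline realization in $\cL$. By Grothendieck--Messing theory, $x$ lifts along a nilpotent divided power thickening exactly when its realization there lies in $F^0$.
\end{enumerate}

Let $C\subset\cN$ be a nonempty quasi-compact closed subscheme. On $C$, the universal quasi-isogeny and its inverse have bounded denominators. Hence $\Lambda(C)=\{x:C\subset\cZ(x)\}$ is a lattice of full rank, the set $\{x:C\cap\cZ(x)\neq\emptyset\}$ is bounded, and the stabilizer of $C$ is compact and open.

By Witt's theorem, the tuples with the Gram matrix of a basis of $L$ form one closed $\SO(\V)$-orbit, if $L$ has rank less than $2k$. A bounded part of this orbit meets only finitely many orbits of a compact open subgroup. Since $\SO(\V)$ has finitely many orbits on vertex lattices, we obtain:
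\begin{equation}\label{eqcocompact}
\cZ(L)_{\rm red}\ \text{is quasi-compact modulo}\ \SO(L^\perp).
\end{equation}

\subsection{Hasse invariants}
We follow Ogus \cite{Ogus}. Put $\cN_0=\cN$ and $v_0=p$, and let $\cN_1$ be the special fiber. On $\cN_1$, the maps $p\Phi$ and $\Phi$ induce canonical linear maps
\[
\Phi_{-1}:(\cV/F^0)^{(p)}\to\cV,\qquad\Phi_0:(F^0/F^1)^{(p)}\to\cV/\operatorname{im}\Phi_{-1}.
\]
Let $u_1$ be the image under $\Phi_{-1}$ of a local generator of $\cV/F^0=\omega^{-1}$. It is horizontal. Suppose that $u_i$ has been defined on $\cN_i$. Let $v_i$ be its class in $\cV/F^0$, and let $\cN_{i+1}\subset\cN_i$ be the zero locus of $v_i$. On $\cN_{i+1}$ we have $u_i\in F^0$, and we let $u_{i+1}$ be a lift of $\Phi_0(u_i^{(p)})$.

The section $u_i$ is well defined modulo $u_1,\dots,u_{i-1}$, which lie in $F^0$ on $\cN_i$. It is homogeneous of degree $p^i$ in the generator. So $\cN_i$ is canonical, and $v_i$ is an $\SO(\V)$-invariant section of $\omega^{p^i-1}$ on it. In the notation of \eqref{eqPhi},
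\begin{equation}\label{eqv}
v_1\equiv g_{11},\qquad v_2\equiv g_{12}\,\sigma(g_{21})\pmod p.
\end{equation}

The group $\cX$ is defined over the spectrum of each complete local ring of $\cN$. Call a prime of such a ring \emph{open} if it contains an ideal of definition of $\cN$. By (N1), a prime containing $p$ is open exactly when $\cX$ is supersingular there.

\begin{Lem}\label{height}
At a geometric point over a non-open prime containing $p$, we have $\cL=\cL_-\oplus\cL_0\oplus\cL_+$. Here $\cL_0$ has slope $0$, and $\cL_\pm$ has rank $\eta$ and slope $\pm1/\eta$, for an integer $1\leq\eta\leq k$ called the height. Moreover:
\begin{enumerate}
\item $T=\cL^{\Phi=1}$ is a $\Z_p$-form of $\cL_0$, isometric to $H_{k-\eta}$;
\item $F^1\subset\cL_+/p$ and $u_1\in\cL_-/p$;
\item $v_1=\dots=v_{\eta-1}=0$ and $v_\eta\neq0$.
\end{enumerate}
\end{Lem}

\begin{proof}
The Hodge slopes are $-1,0,\dots,0,1$, and $\cL$ is not isoclinic. So the negative Newton slopes add up to $-1$, and the break points of the Newton polygon lie on the Hodge polygon. The Newton--Hodge decomposition \cite[Theorem 1.6.1]{Katz} gives the three summands and (2). The summands $\cL_\pm$ are isotropic and dual to each other, and $\cL_0$ is orthogonal to both. Thus $\det(\cL_-\oplus\cL_+)$ has a $\Phi$-fixed generator of self-pairing $(-1)^\eta$. So $T$ is self-dual of determinant $(-1)^{k-\eta}$, which proves (1).

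On $\cL_-$, the operator $\Psi=\Phi^{-1}$ is integral and topologically nilpotent, with cokernel of length $1$. Hence $\Psi^\eta\cL_-=p\cL_-$. The part of $F^0$ in $\cL_-/p$ is the image of $\Psi\cL_-$, and $u_1$ generates the image of $\Psi^{\eta-1}\cL_-$. Inductively $u_i$ generates $\Psi^{\eta-i}\cL_-/\Psi^{\eta-i+1}\cL_-$ for $i\leq\eta$. This proves (3).
\end{proof}

In particular all primes of $\cN_{k+1}$ are open, so $\cN_{k+1}$ is a scheme. Its dimension is at most $k-2$ by (N2). Hence $p,v_1,\dots,v_k$ is locally a regular sequence.

\begin{Prop}\label{support}
Let $M\subset\V$ be a lattice, $W=M^\perp$ and $\cY=\cZ(M)\cap\cN_h$.
\begin{enumerate}
\item If $\dim W=h+1$, then $\cY$ is a scheme.
\item Let $\dim W=h+2$, and let $A$ be the quotient of a complete local ring of $\cY$ by a non-open prime. Then $W$ is anisotropic, so that $h\leq2$, and $\dim A=1$. If $h=0$, then $A$ has characteristic $0$.
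\end{enumerate}
\end{Prop}

\begin{proof}
Assume that $\dim W\leq h+2$, and let $A$ be such a quotient, with fraction field $\sK$. For (1) we must show that $\dim W=h+2$.

Let $e$ generate $F^1$. By (N3), $\delta\mapsto\nabla_\delta e$ embeds the continuous $\Zb$-derivations $A\to\sK$ into $(F^0/F^1)_\sK$. If $u\in F^0_\sK$ is horizontal, differentiating $(e,u)=0$ gives $(\nabla_\delta e,u)=0$. So $m$ horizontal sections of $F^0_\sK$ which are independent modulo $F^1$ bound the dimension of the space of derivations by $2k-2-m$. This dimension is $\dim A$ in characteristic $p$, and $\dim A-1$ in characteristic $0$.

\emph{Characteristic $p$.} Apply Lemma \ref{height} over $\overline\sK$. We have $\eta\geq\max(h,1)$ and $M\subset T$. Let $U$ be the orthogonal complement of $M$ in $T\otimes\Q_p$. Since $T$ is split, $W\perp(-U)$ is Witt equivalent to $\mathbb B$. Its dimension is $2\dim W-2\eta$, so $\dim W\geq\eta+2$. This forces $\dim W=h+2$ and $\eta=h\geq1$. Then $W\perp(-U)\cong\mathbb B$, so $W$ is anisotropic and $h\in\{1,2\}$.

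Put $M'=(M\otimes\Q_p)\cap\End(\cX_\sK)$. An endomorphism is divisible by $p$ exactly when it kills $\cX[p]$, and this can be tested over $\overline\sK$. So Dieudonn\'e theory gives $M'=(M\otimes\Q_p)\cap T$, a direct summand of $T$. A basis of $M'$ therefore gives $2k-2-h$ horizontal sections of $F^0_\sK$ which are independent in $\cL_0/p$. If $h=2$, we add $u_1$. By Lemma \ref{height}(2) we may take $m=2k-3$ in both cases. Thus $\dim A=1$.

\emph{Characteristic $0$.} Here $h=0$. The nondegenerate space $M\otimes\sK$ lies in $F^0_\sK$, so it embeds in $(F^0/F^1)_\sK$. Hence $\dim W=2$, and $m=2k-2$ gives $\dim A=1$. Thus $\sK$ is finite over $\Qb$, and $\cV_\sK=\V\otimes\sK$. The line $F^1$ is an isotropic line of $W\otimes\sK$. If $W$ were hyperbolic, $F^1$ would be spanned by some $y\in W$. By (N4), a multiple of $y$ would lift to the ring of integers of $\sK$. Its realization lies in $F^1$, so it would act by zero on the Lie algebra of $\cX$. A nonzero endomorphism of a formal group in characteristic $0$ cannot do so.
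\end{proof}

\subsection{The regularized intersection number}
Let $W$ be a nondegenerate quadratic space which is not a hyperbolic plane, and let $G=\SO(W)$. There are discrete, torsion-free, cocompact subgroups $\Gamma\subset G$ \cite{BH}. There is a nonzero invariant measure $\mu$ on $G$, possibly negative, with $\mu(\Gamma\backslash G)=\chi(\Gamma)$ for all such $\Gamma$ \cite[\S3]{Serre}. This is the Euler--Poincar\'e measure. If $W$ is anisotropic, then $\Gamma=1$ and $\mu(G)=1$.

Let $W=L^\perp$, and let $\cY\subset\cZ(L)$ be a $G$-stable closed subscheme. The group $\Gamma$ acts freely and properly on $\cY$. By \eqref{eqcocompact} the quotient is a proper algebraic space. For a $G$-equivariant coherent sheaf $\mathcal H$ on $\cY$ put
\[
\chi_G(\mathcal H)=\chi(\Gamma\backslash\cY,\mathcal H)/\chi(\Gamma).
\]
For a compact open $K\subset G$ and a $K$-equivariant coherent sheaf $\cE$ with quasi-compact support, put $\Ind_K^G\cE=\bigoplus_{g\in G/K}g_*\cE$.

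\begin{Lem}\label{devissage}
The sheaves $\Ind_K^G\cE$ generate the Grothendieck group of $G$-equivariant coherent sheaves on $\cY$. This also holds when $W$ is a hyperbolic plane. In all other cases
\[
\chi_G(\Ind_K^G\cE)=\chi(\cE)/\mu(K),
\]
so $\chi_G$ is independent of $\Gamma$.
\end{Lem}

\begin{proof}
Let $C$ run over the irreducible components of largest dimension of the support of $\mathcal H$. They form finitely many orbits. Let $\mathcal H_C$ be the subsheaf of sections supported on $C$. Then $\bigoplus_C\mathcal H_C$ is a finite sum of induced sheaves. Its map to $\mathcal H$ has kernel and cokernel of smaller dimension, and we use induction. For the formula, note that $\Gamma$ acts freely on $G/K$ with $\chi(\Gamma)/\mu(K)$ orbits.
\end{proof}

For a coherent sheaf $\mathcal H$ on $\cN$ and $x\neq0$, let $\partial_x\mathcal H$ be the class of the cokernel minus the class of the kernel of $\mathcal H(-\cZ(x))\to\mathcal H$. Both are sheaves on $\cZ(x)$. For $\mathcal H$ on $\cN_i$, define a class $\partial_i\mathcal H$ on $\cN_{i+1}$ in the same way from $v_i:\mathcal H\otimes\omega^{1-p^i}\to\mathcal H$. These operations are additive, by the snake lemma. They apply to sheaves which are equivariant under a group fixing $x$. The operation $\partial_x$ commutes with $\partial_i$ and $\partial_{x'}$, since the two composites are the Euler characteristic of the same double complex.

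For a lattice $L$ with basis $x_1,\dots,x_r$ put
\[
z_h(L)=\partial_{x_1}\cdots\partial_{x_r}\,\partial_{h-1}\cdots\partial_0\,[\cO_\cN].
\]
This is an $\SO(L^\perp)$-equivariant class on $\cZ(L)\cap\cN_h$. For $h\leq k+1$ it is the class of the derived tensor product of $\cO_{\cN_h}$ and the $\cO_{\cZ(x_i)}$. Each further $\partial_i$ multiplies the class by $1-\omega^{1-p^i}$ on the supersingular locus.

\begin{Def}\label{defI}
Let $L$ have rank $2k-1-h$, and put $G=\SO(L^\perp)$. We call $L$ \emph{exceptional} if $L^\perp$ is a hyperbolic plane, that is, if $h=1$ and $\xi_L=1$. If $L$ is not exceptional, put
\[
I_h^j(L)=\tfrac12\chi_G\big(z_h(L)\otimes\omega^j\big)\quad(j\in\Z),\qquad I_h(L)=I^0_h(L).
\]
If $L$ is exceptional, identify $G$ with $\Q_p^\times$ through its action on an isotropic line, and put
\[
I_1(L)=\chi\big(p^\Z\backslash\cZ(L),\ z_0(L)\otimes(1-\omega)\big).
\]
\end{Def}

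Both definitions make sense by Proposition \ref{support}. They involve a basis of $L$, but we shall prove Theorem \ref{main} for every basis.

\section{Inductive formulas of the intersection numbers}\label{secind}

\subsection{Components in the supersingular locus}
For curves, the following lemma appears in \cite{LZ}.

\begin{Lem}\label{schwartz}
Let $\cE$ be a coherent sheaf on a quasi-compact closed subscheme of $\cN$. Put $\phi_\cE(x)=\chi(\partial_x\cE)$ for $x\neq0$, and $\phi_\cE(0)=\chi(\cE)-\chi(\cE\otimes\omega)$. Then $\phi_\cE$ is locally constant with compact support on $\V$.
\end{Lem}

\begin{proof}
By additivity we may take $\cE=\cO_C$ with $C$ integral. We know that the support of $\phi_\cE$ is bounded, and we show that $\phi_\cE$ is invariant under $\Lambda(C)$. If $x\notin\Lambda(C)$, then $\phi_\cE(x)=\chi(\cO_{C\cap\cZ(x)})$, and $C\cap\cZ(x)$ depends only on $x$ modulo $\Lambda(C)$.

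Let $0\neq x\in\Lambda(C)$, and let $\mathcal I$ be the ideal of $\cZ(x)$. Pairing $F^1$ with the realization of $x$ modulo $\mathcal I^2$ gives a map $\omega|_{\cZ(x)}\to\mathcal I/\mathcal I^2$. It is surjective by (N4), hence an isomorphism. So $\cO(-\cZ(x))|_C\cong\omega|_C$, and $\phi_\cE(x)=\phi_\cE(0)$.
\end{proof}

Let $W$ have dimension $w\geq3$. Let $x\in W$ be anisotropic, and assume that its orthogonal complement in $W$ is not a hyperbolic plane. Let $\mu$ and $\mu_x$ be the Euler--Poincar\'e measures of $G=\SO(W)$ and of the stabilizer $G_x$. For a locally constant function $\phi$ on $W$ with compact support, put
\[
O(x,\phi)=\int_{G_x\backslash G}\phi(g^{-1}x)\,\frac{d\mu}{d\mu_x}.
\]
If $\phi$ is invariant under a compact open subgroup $K$, then
\begin{equation}\label{equnfold}
\frac{O(x,\phi)}{\mu(K)}=\sum_{g\in G_x\backslash G/K}\frac{\phi(g^{-1}x)}{\mu_x(G_x\cap gKg^{-1})}.
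\end{equation}
The next proof adapts the Euler--Poincar\'e functions of Kottwitz \cite{Kot} to the action on $W$.

\begin{Lem}\label{germ}
For small $x$, we have $O(px,\phi)-p^{w-2}O(x,\phi)=(1-p^{w-2})\,\phi(0)$.
\end{Lem}

\begin{proof}
First let $\phi(0)=0$. Let $\lambda_a$ be the measure on $\{q=a\}\smallsetminus\{0\}$ obtained by dividing a Haar measure of $W$ by $dq$. The map $q$ is submersive on the support of $\phi$, so $\lambda_a(\phi)$ is constant for $a$ near $0$. By Witt's theorem $O(x,\cdot)=c(x)\lambda_{q(x)}$ for a constant $c(x)$. Multiplication by $p$ carries $O(x,\cdot)$ to $O(px,\cdot)$, and $\lambda_a$ to $p^{w-2}\lambda_{p^2a}$. So $c(px)=p^{w-2}c(x)$, which proves this case.

By linearity, it remains to find one function $\phi_0$ with $\phi_0(0)=1$ and $O(x,\phi_0)=1$ for small $x$. For a submodule $A\subset W$, let $\cP(A)$ be the poset of vertex lattices of $W$ containing $A$. We regard it as a simplicial complex.

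Let $A\subset A'$ be integral of full rank with $pA'\subset A$. For $\Lambda\in\cP(A)$, the dual of $\Lambda\cap A'^\vee$ is $\Lambda^\vee+A'$, and $p(\Lambda^\vee+A')\subset\Lambda\cap A'^\vee$. So all terms of
\[
\Lambda\ \supset\ \Lambda\cap A'^\vee\ \subset\ (\Lambda\cap A'^\vee)+A'
\]
lie in $\cP(A)$. They are monotone in $\Lambda$, and the last defines a retraction onto $\cP(A')$. Comparable maps of posets are homotopic, so $\cP(A')\subset\cP(A)$ is a homotopy equivalence.

Now let $y\in W$ with $q(y)\in\Z_p$, and choose a maximal integral lattice $\Lambda_0\ni y$. It is a vertex lattice, and $\cP(\Lambda_0)$ is a point. Hence each $\cP(p^i\Lambda_0+\Z_py)$ is contractible, and so is their increasing union $\cP(\Z_py)$.

Take $y=0$ or $y=x$, and write $\mu_0=\mu$. The stabilizers in $G_y$ of simplices of $\cP(\Z_py)$ are compact and open and fix the vertices. There are finitely many orbits, by the argument for \eqref{eqcocompact}. For a torsion-free cocompact lattice $\Gamma\subset G_y$, the quotient $\Gamma\backslash\cP(\Z_py)$ is thus a finite $K(\Gamma,1)$. Counting its cells gives
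\begin{equation}\label{eqEP}
\sum_{\tau\in G_y\backslash\cP(\Z_py)}\frac{(-1)^{\dim\tau}}{\mu_y(G_y\cap G_\tau)}=1.
\end{equation}
Let $\Lambda_\tau$ be the smallest lattice in the simplex $\tau$, and put
\[
\phi_0=\sum_{\tau\in G\backslash\cP(0)}\frac{(-1)^{\dim\tau}}{\mu(G_\tau)}\,\mathbf 1_{\Lambda_\tau}.
\]
Then \eqref{eqEP} for $y=0$ says that $\phi_0(0)=1$. By \eqref{equnfold}, the case $y=x$ says that $O(x,\phi_0)=1$.
\end{proof}

\subsection{Formal arcs}
Let $A$ be the ring of integers of a finite extension of $\Qb$ if $h=0$, and let $A=\bF[[t]]$ if $h\in\{1,2\}$. Let $c:\Spf A\to\cN_h$ be a morphism for which $\epsilon=\ord_A(c^*v_h)$ is finite. Let $a(x)$ be the length of $c^{-1}\cZ(x)$. The lifting criterion in the next proof is the one used in the decay lemmas of \cite{MST,JSY}.

\begin{Lem}\label{arc}
Suppose that all $a(p^ix)$ are finite. Then $a(px)=p^ha(x)+\epsilon$ for small $x$.
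\end{Lem}

\begin{proof}
By rigidity of quasi-isogenies, $a(p^ix)\to\infty$. So we may assume that $a=a(x)>\epsilon$.

Let $h=0$. Then $x$ is defined over $A/p$. Since $p$ is odd, (N4) applies to the quotients of $A$ lying over $A/p$. So $a(x)$ is the order of the class of the realization of $x$ in $\cV_A/F^0$. This class is linear in $x$, which gives the formula.

Let $h\geq1$. Lift $c$ to $S=\Zb[[t]]$, put $\sigma(t)=t^p$, and choose coordinates as in \eqref{eqPhi}. For $b\geq1$, let $S_b$ be the ring of series $\sum\gamma_it^i\in\Qb[[t]]$ with all $\lfloor i/b\rfloor!\,\gamma_i$ integral. Then $\sigma(S_b)\subset S_{pb}$, and elements of $S_b$ have integral coefficients in degrees less than $2b$. The divided power envelope of $(p,t^a)\subset S$ maps to $S_a$. So $x$ gives a $\Phi$-fixed vector $(\alpha,y,\beta)$ with entries in $S_a$. A $\Phi$-fixed vector over $\Qb[[t]]$ is determined by its constant term. Hence the vector of $px$ is $p(\alpha,y,\beta)$.

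Give the thickening $\bF[t]/t^{a+1}\to\bF[t]/t^a$ the trivial divided powers. The realization of $x$ on it is the reduction of $(\alpha,y,\beta)$, truncated after degree $a$. By (N4), $a(x)$ is therefore the least degree in which the coefficient of $\alpha$ is not in $p\Zb$. Likewise $a(px)$ is the least such degree for $p\alpha$.

If $h=1$, the first row of \eqref{eqPhi} gives $p\alpha\equiv g_{11}\sigma\alpha \pmod{pS_{pa}}$.

If $h=2$, then $g_{11}\in pS$. The first row shows that $\alpha\in S_{pa}$. The other rows show that $p\beta\in S_{pa}$ and $py\equiv g_{21}\sigma\alpha\pmod{pS_{pa}}$. Substituting in the first row, we get
\[
p\alpha=g_{11}\sigma\alpha+g_{12}\sigma(py)+p\,g_{13}\sigma(p\beta)\equiv g_{12}\sigma(g_{21})\,\sigma^2\alpha\pmod{pS_{p^2a}}.
\]

In both cases \eqref{eqv} shows that $p\alpha\equiv v_h\,\sigma^h\alpha\pmod p$ in degrees less than $2p^ha$. The first nonzero term of the right side has degree $p^ha+\epsilon$, which is less than $2p^ha$.
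\end{proof}

\subsection{The formula for small vectors}
For $x\in M^\perp$ we write $M_x=M+\Z_px$, with the basis obtained by adding $x$ to a basis of $M$.

\begin{Prop}\label{key}
Let $M$ have rank $2k-2-h$, and let $x\in W=M^\perp$ be an anisotropic vector such that $M_x$ is not exceptional.
\begin{enumerate}
\item If $M$ is not exceptional, there are a function $R:\Z\to\Q$ and a number $b$ such that, for each $j$ and for small $x$,
\begin{align}
I_h^j(M_{px})-p^hI_h^j(M_x)&=(1-p^h)\big(R(j)-R(j+1)\big)+b,\label{eqkey1}\\
I_{h+1}^j(M)&=R(j)-R(j+1-p^h)+b.\label{eqkey2}
\end{align}
\item If $M$ is exceptional, then $I_0(M_{px})-I_0(M_x)=I_1(M)$ for small $x$.
\end{enumerate}
\end{Prop}

\begin{proof}
Put $G=\SO(W)$ and $\cY=\cZ(M)\cap\cN_h$. We have $\dim W=h+2$ and
\[
z_h(M_x)=\partial_xz_h(M),\qquad z_{h+1}(M)=\partial_hz_h(M).
\]

\emph{Case 1: $W$ is isotropic and $h\geq1$.} By Proposition \ref{support}, $\cY$ is a scheme. Put $R(j)=\frac12\chi_G(z_h(M)\otimes\omega^j)$ and $b=0$. Then \eqref{eqkey2} follows from the definition of $\partial_h$. Next, decompose an induced sheaf according to the orbits of $G_x$ on $G/K$. Lemma \ref{devissage} and \eqref{equnfold} give
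\[
\chi_{G_x}(\partial_x\Ind_K^G\cE)=\sum_{g\in G_x\backslash G/K}\frac{\phi_\cE(g^{-1}x)}{\mu_x(G_x\cap gKg^{-1})}=\frac{O(x,\phi_\cE|_W)}{\mu(K)}.
\]
By Lemmas \ref{schwartz} and \ref{germ}, the class $z=\Ind_K^G\cE$ therefore satisfies
\[
\chi_{G_x}(\partial_{px}z)-p^h\chi_{G_x}(\partial_xz)=(1-p^h)\frac{\phi_\cE(0)}{\mu(K)}=(1-p^h)\big(\chi_G(z)-\chi_G(z\otimes\omega)\big)
\]
for small $x$. By Lemma \ref{devissage} the outer terms also agree for $z=z_h(M)\otimes\omega^j$. This is \eqref{eqkey1}.

\emph{Case 2: $W$ is anisotropic.} Now $\cY$ is a noetherian formal scheme, by \eqref{eqcocompact}, and no regularization occurs. Given a coherent sheaf on $\cY$, divide it by the sections killed by a power of an ideal of definition. The associated primes of the completed stalks of the quotient are not open. By Proposition \ref{support} they have dimension $1$. So the quotient is supported on finitely many formal branches through closed points. Normalizing these, we can write
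\[
z_h(M)=\cE+\sum_cm_c\,[c_*\cO].
\]
Here $\cE$ is a virtual sheaf on a quasi-compact subscheme, and $c$ runs over finitely many arcs. By Proposition \ref{support}(1), no $c$ factors through $\cN_{h+1}$ or through $\cZ(p^ix)$. So Lemma \ref{arc} applies to each $c$, with invariants $a_c$ and $\epsilon_c$. Put $R(j)=\frac12\chi(\cE\otimes\omega^j)$ and $b=\frac12\sum m_c\epsilon_c$. Then \eqref{eqkey2} follows from the definition of $\partial_h$. For small $x$, Lemma \ref{schwartz} gives
\[
I_h^j(M_x)=R(j)-R(j+1)+\tfrac12\sum_cm_c\,a_c(x).
\]
Now \eqref{eqkey1} follows from Lemma \ref{arc}.

\emph{Case 3: $W$ is a hyperbolic plane.} Here $h=0$, and $\cY$ is a scheme. Write $W=\Q_p^2$ with $q(x',x'')=x'x''$, and $z_0(M)=\sum_i\pm\Ind_{K_i}^G\cE_i$ with $K_i\subset\Z_p^\times$. Define a $\Z_p^\times$-invariant function on $W$ by
\[
\phi(y)=\sum_i\pm\sum_{g\in\Z_p^\times/K_i}\phi_{\cE_i}(g^{-1}y).
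\]
Then $I_1(M)=\phi(0)$ and $2I_0(M_x)=\sum_{n\in\Z}\phi(p^nx',p^{-n}x'')$. For an invariant function vanishing at $0$, this sum is a fixed multiple of its integral against $\lambda_{q(x)}$, so it is constant for small $x$. For $\mathbf 1_{\Z_p^2}$ the sum is $\ord q(x)+1$. Hence replacing $x$ by $px$ adds $2\phi(0)$, which proves (2).
\end{proof}

\section{Comparison: the Siegel series and the intersection numbers}\label{seccomp}

For $L\subset\V$ of rank $2k-1-h$, put $A_h(L)=-\frac{d}{dY}\big|_{Y=1}\cD_h(L;Y)$. For $h=0$, the polynomial $\cD_0(L;Y)=\cF_L^\circ(p^{-k}Y)$ is $\mathrm{Den}^+(Y,L)$ in the notation of \cite{LZ}. We use their main theorem, with the functional equation recalled there.

\begin{Thm}[{Li--Zhang \cite[\S1.2]{LZ}}]\label{LZ}
Let $L\subset\V$ have rank $2k-1$. Then $\cD_0(L;1)=0$, and the Euler characteristic of $z_0(L)$ on each component of $\cN$ is $A_0(L)$.
\end{Thm}

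They state this for one component. Translation by $\SO(\V)$ gives the other. We also need the twists by $\omega$.

\begin{Lem}\label{base}
$I_0^j(L)=A_0(L)$ for every $j$.
\end{Lem}

\begin{proof}
It suffices to show that $z_0(L)$ is a combination of classes of points of the proper scheme $\cZ(L)$. Let $\mathcal I$ be the ideal of $\cZ(L)$, and filter the Koszul complex of the $\cZ(x_i)$ by the powers of $\mathcal I$, as in \cite[IV.A.3]{SerreLA}. This shows that $z_0(L)$ is the class of the Koszul complex of $\mathrm{gr}_{\mathcal I}\cO_\cN$. The cone $\Spec\mathrm{gr}_{\mathcal I}\cO_\cN$ is a scheme of dimension $2k-1$ in the total space of $\bigoplus_i\cO(\cZ(x_i))|_{\cZ(L)}$. Our class is its derived intersection with the $2k-1$ coordinate divisors.

Intersecting an integral subscheme $C$ with a divisor gives either the class of a divisor on $C$, or the difference of two line bundles on $C$. Either is a combination of sheaves of smaller dimension. After $2k-1$ steps only points remain.
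\end{proof}

\begin{Lem}\label{Arec}
If $L\subset\V$ is integral of rank $2k-1-h$ and $d$ is a cut, then
\[
A_h(L)=\sum_{j=1}^dc_j\,p^{hj}\sum_{L'\in\cG_j}A_h(L')+A_{h+d}(L_0).
\]
\end{Lem}

\begin{proof}
Put $X=p^{-k}Y$. The definition of $\cF_L^\circ$ turns \eqref{eqD} into
\[
\cD_h(L;Y)=\frac{P_h(X)\,\cF_L(p^hX)}{(1-X)\prod_{i=1}^{k-1}(1-p^{2i}X^2)}.
\]
We have $P_h(X)P_d(p^hX)=P_{h+d}(X)$ and $p^{2k-h}(p^hX)^2=p^hY^2$. So Theorem \ref{analytic} becomes
\begin{equation}\label{eqDrec}
\cD_h(L;Y)=\sum_{j=1}^dc_j\,(p^hY^2)^j\sum_{L'\in\cG_j}\cD_h(L';Y)+\cD_{h+d}(L_0;Y).
\end{equation}
Every integral $M\subset\V$ of rank $2k-2-h$ occurs as $L_0$ with $d=1$: take $L=M_x$ with $x\in M^\perp$ anisotropic and small. So Theorem \ref{LZ} and induction on $h$ show that $\cD_h(L;1)=0$ for all $h$ and $L\subset\V$. Now differentiate \eqref{eqDrec} at $Y=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
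Both sides vanish on lattices which are not integral. We show by induction on $h$ that $I_h^j(L)=A_h(L)$ for all $j$ and all non-exceptional $L$. The case $h=0$ is Lemma \ref{base}.

Assume the statement for $h$, and let $M$ be integral and non-exceptional of rank $2k-2-h$. Choose an anisotropic $x\in M^\perp$ such that $M_x$ is not exceptional. This excludes one square class of $q(x)$ if $\dim M^\perp=3$, and nothing otherwise, so it is possible. By the induction hypothesis and Lemma \ref{Arec}, the left side of \eqref{eqkey1} is $A_{h+1}(M)$ for small $x$. Hence
\[
(1-p^h)\big(R(j)-R(j+1)\big)+b=A_{h+1}(M)\qquad\text{for all }j.
\]
If $h=0$, then \eqref{eqkey2} gives $I_1^j(M)=b=A_1(M)$. If $h\geq1$, the displayed equation shows that $R$ is an affine function. Then the right sides of \eqref{eqkey1} and \eqref{eqkey2} agree, and again $I_{h+1}^j(M)=A_{h+1}(M)$. This completes the induction.

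If $M$ is exceptional, Proposition \ref{key}(2) and Lemmas \ref{base} and \ref{Arec} give $I_1(M)=A_1(M)$. Finally, \eqref{eqvalue} follows by differentiating the factor $1-Y^2$ in \eqref{eqD}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geometric}]
Combine Theorem \ref{main} with Lemma \ref{Arec}.
\end{proof}

\begin{Rmk}
If $L^\perp$ is anisotropic, the induction uses only Case 2 of Proposition \ref{key}, which applies to each component of $\cN$ separately. So each component contributes exactly $I_h(L)$. For $k=2$ a component is the deformation space of a pair of supersingular elliptic curves, and
\[
I_0=\alpha_p(a_1,a_2,a_3),\qquad I_1=\mathcal T_{a_1,a_2},\qquad I_2=2(1+p+\dots+p^{a_1}),\qquad I_3=2(p+1).
\]
\end{Rmk}

\section{Application 1: Arbitrary self-dual lattices and all special values}\label{secapp1}

Let $V$ be any self-dual $\Z_p$-lattice of rank $m\geq3$, and choose a self-dual $M$ with $V\perp M\cong H_k$. The Hasse invariants and Definition \ref{defI} make sense on the Rapoport--Zink space $\cN^V$ of $V$. Let $I_h^V(L)$ be the resulting number, for a lattice $L$ of special quasi-endomorphisms of rank $m-1-h$.

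\begin{Cor}\label{allV}
$I_h^V(L)=-\frac{d}{dY}\big|_{Y=1}\cD_h(M\perp L;Y)$.
\end{Cor}

\begin{proof}
The inclusion $V\subset H_k$ identifies $\cN^V$ with $\cZ(M)\subset\cN$, compatibly with special divisors and group actions (\cite[Lemma 3.2.2]{LZhu}, \cite[\S4]{LZ}). Its codimension is the rank of $M$, so $z_0(M)=[\cO_{\cN^V}]$. On $\cN^V$, the crystal $\cL$ is the orthogonal sum of the crystal of $V$ and the constant crystal $M$. So $\omega$ and the $v_i$ restrict to those of $\cN^V$. Hence $I_h^V(L)=I_h(M\perp L)$.
\end{proof}

\begin{Rmk}
Here is a check in which $\chi(\Gamma)$ matters. Let $V$ be non-split of rank $4$, and let $L=\Z_px$ with $\ord q(x)=1$. On each component of $\cN^V$, the special fiber of $\cZ(x)$ is a union of projective lines indexed by a tree of valence $p+1$ \cite{Ter}. The bundle $\omega^{p-1}$ has degree $(p-1)^2$ on each line. A quotient of the tree with $n$ vertices has Euler characteristic $n(1-p)/2$, so $I_2^V(L)=2(1-p)$. On the other side we take $k=3$. Then $\cF^\circ_{M\perp L}(X)=1-p^2X$, and \eqref{eqvalue} gives the same number.
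\end{Rmk}

\begin{Cor}\label{allvalues}
Let $L$ be any $\Z_p$-lattice of rank $r$, and let $s\geq(1-r)/2$ be an integer. Put $k=r+1+s$ and $h=r+1+2s$. Then $L$ embeds in $\V$, and $I_h(L)$ is the nonzero multiple \eqref{eqvalue} of $\cF_L^\circ(p^s)$. In particular, given $r$ and $\xi_L$, these intersection numbers determine $\cF_L(X)$.
\end{Cor}

\begin{proof}
We have $2k-r\geq3$, so $\V$ represents every quadratic space of dimension $r$. Also $h\geq2$, so \eqref{eqvalue} applies.
\end{proof}

\section{Application 2: Intersection numbers on the supersingular strata}\label{secapp2}

For $1\leq\nu\leq k-1$, let $\Sigma_\nu$ be the sum of the cycles $S_\Lambda$ over the vertex lattices of type $2\nu$. Its support is the locus where the Artin invariant is at most $\nu$. The next lemma is a local form of the relations between these strata found by Ekedahl and van der Geer \cite{EG} for K3 surfaces.

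\begin{Lem}\label{boundary}
Let $\Lambda$ have type $2\nu\geq4$. There is a canonical effective divisor on $S_\Lambda$ which has line bundle $\omega^{p^\nu+1}$ and support $\bigcup_{\Lambda'\supsetneq\Lambda}S_{\Lambda'}$.
\end{Lem}

\begin{proof}
Put $\Omega=(\Lambda^\vee/\Lambda)\otimes\bF$. At a closed point $z$ of $S_\Lambda$, the self-dual lattice $\cL_z\supset\Lambda\otimes\Zb$ defines a Lagrangian $Q\subset\Omega$. The realizations of $p\Lambda^\vee$ span a subspace of $\cV_z$ isomorphic to $\Omega/Q$. So they span a subbundle $E\subset F^0$ of rank $\nu$.

In $\Omega/Q$, the line $F^1$ is the image of $\Phi^{-1}Q$, and $u_1$ spans the image of $\Phi Q$. Thus $\Phi_0$ induces an isomorphism $(E/F^1)^{(p)}\to E/\langle u_1\rangle$. In particular all $u_i$ lie in $E$, so all $v_i$ vanish on $S_\Lambda$; this much also holds for $\nu=1$. Moreover $u_1,\dots,u_i$ span the image of $\Phi Q+\dots+\Phi^iQ$.

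Let $e$ generate $F^1$, and consider
\[
s=e\wedge u_1\wedge\dots\wedge u_{\nu-1},\qquad s'=u_1\wedge\dots\wedge u_\nu.
\]
These define canonical sections of $\det E\otimes\omega^{-1+p+\dots+p^{\nu-1}}$ and of $\det E\otimes\omega^{p+\dots+p^\nu}$. We have $s'(z)\neq0$ exactly when $Q+\dots+\Phi^\nu Q=\Omega$. This holds exactly when $Q$ has no nonzero $\Phi$-stable subspace, that is, when $\Lambda(z)=\Lambda$. The isomorphism above shows that $\operatorname{div}s'=p\operatorname{div}s$. So $\operatorname{div}(s'/s)=(p-1)\operatorname{div}s$ is the required divisor.
\end{proof}

\begin{Thm}\label{artin}
Let $1\leq\nu\leq k-1$ and $h=2k-\nu$. There is a constant $\kappa>0$, depending only on $p$, $k$ and $\nu$, such that every $L\subset\V$ with a basis $x_1,\dots,x_{\nu-1}$ satisfies
\[
\chi_{\SO(L^\perp)}\Big(\partial_{x_1}\cdots\partial_{x_{\nu-1}}\bigoplus_{\Lambda\text{ of type }2\nu}\cO_{S_\Lambda}\Big)=\kappa\,A_h(L).
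\]
\end{Thm}

\begin{proof}
Put $G=\SO(L^\perp)$. For an $\SO(\V)$-invariant, locally finite cycle $Z=\sum m_CC$ on $\cN_{\rm red}$ of pure dimension $n\geq\nu-1$, put
\[
\langle Z\rangle=\sum_{C\bmod G}\frac{m_C}{\mu(G_C)}\big(\cZ(x_1)\cdots\cZ(x_{\nu-1})\cdot c_1(\omega)^{n-\nu+1}\cdot C\big).
\]
Only those $C$ which meet $\cZ(L)$ contribute, so the sum is finite. The left side of the theorem is $\langle\Sigma_\nu\rangle$.

On $\cN_{k+1}$, the class $z_h(L)$ arises from $[\cO_{\cN_{k+1}}]$ by applying the $\partial_{x_i}$ and multiplying by $\prod_{i=k+1}^{h-1}(1-\omega^{1-p^i})$. These are $k-2=\dim\cN_{k+1}$ operations. Decompose $[\cO_{\cN_{k+1}}]$ into induced sheaves for $\SO(\V)$ by Lemma \ref{devissage}. The sheaves of dimension less than $k-2$ contribute nothing to the Euler characteristic, so
\[
2I_h(L)=\prod_{i=k+1}^{h-1}(p^i-1)\cdot\big\langle[\cN_{k+1}]\big\rangle .
\]

The group $\SO(\V)$ is transitive on the components of each $\Sigma_i$. Indeed, vertex lattices of the same type are isometric, and each is preserved by a reflection in a vector with $\ord q=0$ and by one in a vector with $\ord q=1$. Hence $[\cN_{k+1}]$ is a positive multiple of $\Sigma_{k-1}$. For the same reason, the sum over all $\Lambda$ of type $2i$ of the divisors of Lemma \ref{boundary} is a positive multiple of $\Sigma_{i-1}$. For $i>\nu$, use these divisors to represent one factor $c_1(\omega)$, and sum over the $G$-orbits of pairs of components $C'\subset C$. This shows that $\langle\Sigma_i\rangle$ is a positive multiple of $\langle\Sigma_{i-1}\rangle$. None of these constants depends on $L$. So $\langle\Sigma_\nu\rangle=\kappa I_h(L)$, and Theorem \ref{main} completes the proof.
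\end{proof}

\end{document}
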